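\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\F}{\mathbb F}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\vt}{\mathbin{\bar\otimes}}

\begin{document}

\title{A note on close von Neumann algebras\\ and the algebra they generate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Christensen proved that a von Neumann algebra close to an injective one, in the
sense of Kadison and Kastler, is conjugate to it by a unitary in the von Neumann
algebra that the two generate. We determine when this conclusion holds. For
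$M\subset B(\cH)$, it holds for all small unitary perturbations of $M$ if and only
if $M'$ is the direct sum of a finite algebra and an injective one. In particular it
fails for every non-injective $M$ with properly infinite commutant. We also show
that every von Neumann algebra with separable predual is the relative commutant of
a subfactor of $B(\ell_2)\vt L(\F_\infty)$ arbitrarily close to one fixed
subfactor. Lastly, the continuity theorem for Stinespring's dilation, due to
Kretschmann, Schlingemann and Werner for injective ranges, fails for every
non-injective von Neumann algebra.
\end{abstract}

The purpose of this note is to decide where the unitary in the Kadison--Kastler
problem can be found. Let $d(M,M_1)$ be the Hausdorff distance between the unit
balls of two von Neumann algebras $M,M_1\subset B(\cH)$, and let
$M\vee M_1=(M\cup M_1)''$. The problem, which goes back to \cite{KK}, asks whether
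$M_1=UMU^*$ for a unitary $U$ close to $1$ when $d(M,M_1)$ is small. For injective
$M$, Christensen \cite{C1,C3} proved this with
$$U\in M\vee M_1 .$$
A positive solution for arbitrary $M$, with $U\in B(\cH)$, is given in the recent
preprint \cite{OA}. This leaves the question whether Christensen's conclusion holds
in general. Equivalently, are two close subalgebras of a von Neumann algebra $P$
always conjugate in $P$? To our knowledge this had not been decided.

The answer is negative, and we identify all the cases where it is positive. Let us
say that $P$ has property (FI) if it is the direct sum of a finite von Neumann
algebra and an injective one, either of which may be zero. This means that the
properly infinite summand of $P$ is injective. We prove that small unitary
perturbations of subalgebras of $P$ can be implemented inside $P$ exactly when $P$
has (FI) (Theorem \ref{ambient}). Those of $M$ can be implemented inside
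$M\vee M_1$ exactly when $M'$ has (FI) (Theorem \ref{main}). Thus Christensen's
theorem characterizes injectivity. In the negative cases there is no conjugating
unitary at all in the algebra considered, whether close to $1$ or not.

\begin{rem}
Conjugacy inside the ambient algebra was known when the latter is finite \cite{C2};
see \cite{Ino} for subalgebras of finite index. The closest negative result is due
to Pisier \cite{P26} (see also \cite{P07}). He constructs a completely bounded
derivation into $B(H)\vt L(\F_\infty)$ that is not implemented in that algebra,
which is a counterexample to the linearized question. It does not by itself give
close self-adjoint algebras, because the exponential of the implementing operator
need not conjugate the subalgebra into the given ambient algebra. We take from
\cite{P07,P26} the technique of testing a ``row plus column'' decomposition against
a trace (Lemma \ref{noext}). The deformation we use is that of Pytlik and Szwarc
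\cite{PS}, and the passage to an arbitrary non-injective algebra relies on
Haagerup's work \cite{Ha}. The main new step is the estimate in Lemma \ref{close}.
\end{rem}

Unless a corner is indicated, subalgebras and $*$-homomorphisms are unital. We write
c.b., c.p.\ and u.c.p.\ for completely bounded, completely positive and unital
completely positive. Conditional expectations are not assumed to be normal.

\section{Examples of close embeddings of free group factors}\label{s1}

We first construct $*$-homomorphisms $\Pi_r:C^*_\lambda(\F_n)\to B(H)\vt N$ that are
close in c.b.\ norm to $x\mapsto x\otimes1$. We then compute some relative
commutants.

Let $G=\F_n$ be the free group on generators $(g_i)$, where $1\le n\le\infty$. Let
$e$ be its unit, $\cS=\{g_i^{\pm1}\}$ the set of letters and $|g|$ the word length.
A dot indicates a product without cancellation. Thus $g=v\cdot h\cdot w$ means that
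$g=vhw$ and $|g|=|v|+|h|+|w|$, and any of the factors may be $e$.

Let $H=\ell_2(G)$, with basis $(\delta_v)$ and matrix units $(E_{v,w})$, and put
$p=E_{e,e}$. Let $\lambda,\rho$ be the left and right regular representations, and
$L(G)=\lambda(G)''$. Put $L_h\delta_v=\delta_{hv}$ if $hv$ has no cancellation and
$L_h\delta_v=0$ otherwise. Define $R_h\delta_v$ in the same way, using $vh$. For
words $h$ of a given length these are partial isometries with orthogonal ranges, so
\begin{equation}\label{ranges}
\sum\nolimits_{|h|=k}L_hL_h^*\le1,\qquad \sum\nolimits_{|h|=k}R_hR_h^*\le 1 .
\end{equation}

Fix $0\le r<1$ and let $c=\sqrt{1-r^2}$. For $s\in\cS$ define a unitary $\pi_r(s)$
on $H$ by
$$\pi_r(s)\delta_e=r\delta_e+c\delta_s,\qquad
\pi_r(s)\delta_{s^{-1}}=c\delta_e-r\delta_s,$$
and $\pi_r(s)\delta_v=\delta_{sv}$ for $v\notin\{e,s^{-1}\}$. One checks on the basis
that $\pi_r(s^{-1})\pi_r(s)=1$, so $\pi_r$ is a unitary representation of $G$. These
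are the representations of \cite{PS} for a real parameter, and $\pi_0=\lambda$.

We need an explicit formula for $\pi_r(g)$. Put $D=p+c(1-p)$ and
$$\partial_h(g)=\sum_{g=v\cdot h\cdot w}E_{v,w^{-1}},\qquad
\Gamma(g)=\partial_e(g).$$
We claim that
\begin{equation}\label{expand}
\pi_r(g)=\lambda(g)-\Gamma(g)+\sum_{h\in G}r^{|h|}D\partial_h(g)D
-r\sum_{s\in\cS}R_s\partial_s(g)R_{s^{-1}}^* .
\end{equation}
Both sums are finite. To check this, write $g=s_1\dots s_m$ in reduced form, and put
$v_j=s_1\dots s_j$ and $w_j=s_{j+1}\dots s_m$ for $0\le j\le m$. Then
$$\Gamma(g)=\sum_jE_{v_j,w_j^{-1}},\qquad
\sum_hr^{|h|}\partial_h(g)=\sum_{j\le k}r^{k-j}E_{v_j,w_k^{-1}},$$
$$\sum_sR_s\partial_s(g)R_{s^{-1}}^*=\sum_{k<m}E_{v_{k+1},w_k^{-1}} .$$
If $v$ is none of the $w_k^{-1}$, both sides of \eqref{expand} send $\delta_v$ to
$\delta_{gv}$. For $v=w_m^{-1}=e$, an induction on $m$ gives
\begin{equation}\label{vac}
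\pi_r(g)\delta_e=\sum\nolimits_{j=0}^m r^{m-j}D\delta_{v_j}.
\end{equation}
For $k<m$ we have $\pi_r(w_k)\delta_{w_k^{-1}}=c\delta_e-r\delta_{s_{k+1}}$, and so
by \eqref{vac} applied to $v_k$,
$$\pi_r(g)\delta_{w_k^{-1}}
=c\sum\nolimits_{j=0}^kr^{k-j}D\delta_{v_j}-r\delta_{v_{k+1}} .$$
These values agree with the right side of \eqref{expand}, which proves the claim.

Let $q_s$ be the projection onto the span of the words ending with the letter $s$.
We have $\lambda(g)=\sum_{g=vw}E_{v,w^{-1}}$, and $vw$ has a cancellation exactly
when $v$ and $w^{-1}$ end with the same letter. Hence
\begin{equation}\label{gamma}
\Gamma(g)=\lambda(g)-\sum\nolimits_{s\in\cS}q_s\lambda(g)q_s .
\end{equation}
Moreover, for $a,b\in G$,
\begin{equation}\label{sub}
R_a^*\,\Gamma(g)\,R_{b^{-1}}=
\begin{cases}\partial_{ab}(g)&\text{if }|ab|=|a|+|b|,\\ 0&\text{otherwise.}\end{cases}
\end{equation}
Indeed, on either side the $(v,w^{-1})$ entry is $1$ if
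$g=v\cdot a\cdot b\cdot w$ and is $0$ if not.

Now let $N$ be a von Neumann algebra and $\sigma:G\to N$ a unitary representation.
Consider the unitary $V=\sum_vE_{v,v}\otimes\sigma(v)\in B(H)\vt N$, and put
$$\Pi_r(g)=V^*\big(\pi_r(g)\otimes\sigma(g)\big)V\in B(H)\vt N .$$
Since
$V^*(E_{v,w^{-1}}\otimes\sigma(g))V=E_{v,w^{-1}}\otimes\sigma(v^{-1}gw^{-1})$, we have
$\Pi_0(g)=\lambda(g)\otimes1$, and \eqref{expand} becomes
\begin{equation}\label{expand2}
\begin{split}
\Pi_r(g)-\Pi_0(g)={}&\big(D\Gamma(g)D-\Gamma(g)\big)\otimes1
+\sum_{d\ge1}r^d\sum_{|h|=d}D\partial_h(g)D\otimes\sigma(h)\\
&-r\sum_{s\in\cS}R_s\partial_s(g)R_{s^{-1}}^*\otimes\sigma(s)^* .
\end{split}
\end{equation}
By \eqref{vac}, the $(e,e)$ entry of $\Pi_r(g)$ is
\begin{equation}\label{entry}
\Pi_r(g)_{e,e}=r^{|g|}\sigma(g).
\end{equation}

To estimate \eqref{expand2} we impose a condition on $\sigma$. Let
$y=(y_h)_{|h|=d}$ be a finitely supported family of operators on a Hilbert space.
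For $0\le k\le d$, form the matrix with rows indexed by the words $a$ of length $k$
and columns by the words $b$ of length $d-k$, whose entry is $y_{ab}$ if $|ab|=d$ and
$0$ otherwise. Let $[y]_d$ be the largest of the norms of these $d+1$ matrices. We
say that $\sigma$ \emph{has constant} $\kappa$ if
\begin{equation}\label{kappa}
\Big\|\sum\nolimits_{|h|=d}y_h\otimes\sigma(h)\Big\|\le\kappa^d\,[y]_d
\end{equation}
for all $d\ge1$ and all $y$. Taking a single term shows that then $\kappa\ge1$.

Part (i) of the next lemma is the operator valued Haagerup inequality of \cite{HP}
and \cite{Bu}; we recall its proof. Part (ii) uses Haagerup's Cauchy--Schwarz
inequality (\cite[Lemma 2.4]{Ha}, see also \cite[Ch.~7]{Pbook}). It states that for
finite families of operators, with the minimal tensor norm,
\begin{equation}\label{CS}
\Big\|\sum y_j\otimes z_j\Big\|\le
\Big\|\sum y_j\otimes\overline{y_j}\Big\|^{1/2}
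\Big\|\sum z_j\otimes\overline{z_j}\Big\|^{1/2}.
\end{equation}

\begin{lem}\label{const}
{\rm(i)} For any unitary representation $\omega$ of $G$, the representation
$\sigma=\omega\otimes\lambda$ has constant $2$.

{\rm(ii)} If $n<\infty$ and
$\|\sum_{i=1}^n\sigma(g_i)\otimes\overline{\sigma(g_i)}\|\le\theta n$, then $\sigma$
has constant $\sqrt{2\theta n}$.
\end{lem}

\begin{proof}
(i) Sorting according to the part $b$ of $h$ that is cancelled, we have
$\lambda(h)=\sum_{h=a\cdot b}L_aL_{b^{-1}}^*$. So $\sum y_h\otimes\sigma(h)$ is a sum
of $d+1$ terms, one for each value $k$ of $|a|$. The $k$-th term is the product of
the row $(1\otimes\omega(a)\otimes L_a)_a$, the $k$-th matrix above tensored with
$1$, and the column $(1\otimes\omega(b)\otimes L_{b^{-1}}^*)_b$. By \eqref{ranges}
the row and the column are contractions. It remains to note that $d+1\le2^d$.

(ii) The cases $k=0$ and $k=d$ in the definition of $[y]_d$ give
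$$\Big\|\sum y_h\otimes\overline{y_h}\Big\|\le
\Big\|\sum y_hy_h^*\Big\|^{1/2}\Big\|\sum y_h^*y_h\Big\|^{1/2}\le[y]_d^2 .$$
View $y$ as a family indexed by all strings of $d$ letters, equal to $0$ on the
strings that are not reduced. Then \eqref{CS} bounds the left side of \eqref{kappa}
by
$$[y]_d\,\Big\|\Big(\sum\nolimits_{s\in\cS}\sigma(s)\otimes\overline{\sigma(s)}\Big)^d
\Big\|^{1/2}\le[y]_d\,(2\theta n)^{d/2}.$$
\end{proof}

\begin{lem}\label{close}
Assume that $\sigma$ has constant $\kappa$ and that $\kappa r\le1/2$. Then
$\lambda(g)\mapsto\Pi_r(g)$ extends to a $*$-homomorphism
$\Pi_r:C^*_\lambda(G)\to B(H)\vt N$, and
$$\|\Pi_r-\Pi_0\|_{cb}\le8\kappa r .$$
\end{lem}

\begin{proof}
Let $x=\sum x_g\otimes\lambda(g)$ be a finite sum with coefficients in a matrix
algebra, with $\|x\|\le1$. Write $\partial_h(x)=\sum x_g\otimes\partial_h(g)$, and
similarly $\Gamma(x)$ and $\Pi_r(x)$. We omit the identity of the matrix algebra from
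the notation. By \eqref{gamma}, $\|\Gamma(x)\|\le2$. We estimate the three terms
coming from \eqref{expand2}.

Since $\|D\|\le1$ and $\|D-1\|=1-c\le r^2$, the first has norm at most $4r^2$.

Let $y_h=\partial_h(x)$ for $|h|=d$. By \eqref{sub}, the $k$-th matrix associated
with $y$ is $[R_a^*\Gamma(x)R_{b^{-1}}]_{a,b}$. By \eqref{ranges} its norm is at most
$2$, so $[y]_d\le2$. By \eqref{kappa} the second term has norm at most
$2\sum_{d\ge1}(\kappa r)^d\le4\kappa r$.

The third term is $-r$ times the product of the row $(R_s\otimes1)_s$, the diagonal
matrix with entries $\partial_s(x)\otimes\sigma(s)^*$, and the column
$(R_{s^{-1}}^*\otimes1)_s$. So its norm is at most $2r$.

As $r\le\kappa r\le1/2$, we obtain $\|\Pi_r(x)-\Pi_0(x)\|\le8\kappa r$. In
particular $\Pi_r$ is bounded for the norm of $C^*_\lambda(G)$, and the lemma follows
by density.
\end{proof}

The next fact is well known. We use the distance formula of Arveson and Christensen
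(\cite[Prop.~2.1]{C2}, see also \cite[\S2]{CCSSWW}): if $B$ is a unital $C^*$-algebra
of operators and $T$ is an operator on the same space, then the distance from $T$ to
$B'$ is half the c.b.\ norm of the map $x\mapsto xT-Tx$ on $B$.

\begin{lem}\label{spatial}
Let $\alpha_0,\alpha_1:A\to B(\cH)$ be $*$-homomorphisms on a $C^*$-algebra $A$, with
$\|\alpha_1-\alpha_0\|_{cb}\le\ep<2$. Then there is a unitary $U\in B(\cH)$ such that
$\alpha_1=U\alpha_0(\cdot)U^*$ and $\|U-1\|\le\ep$.
\end{lem}

\begin{proof}
Apply the formula to $B=(\alpha_0\oplus\alpha_1)(A)$ and
$T=\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$. The distance is at
most $\ep/2$, and it is attained by weak* compactness. The lower left entry $X$ of a
nearest point of $B'$ satisfies $\alpha_1(x)X=X\alpha_0(x)$ for all $x$, and
$\|X-1\|\le\ep/2$. So $X$ is invertible, $|X|$ commutes with $\alpha_0(A)$, and the
unitary $U=X|X|^{-1}$ is again an intertwiner. Finally
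\begin{equation}\label{polar}
\|U-1\|\le\|1-|X|\,\|+\|X-1\|\le2\|X-1\|.
\end{equation}
\end{proof}

For the rest of this section let $G=\F_\infty$ and $K=\ell_2$. On
$H\otimes K\otimes H$ consider the factors
$$P=B(H)\vt B(K)\vt L(G),\qquad M_0=L(G)\otimes1\otimes1\subset P .$$

\begin{thm}\label{comm}
Let $Q$ be any nonzero von Neumann algebra with separable predual and let $\ep>0$.
There is a unitary $U$ on $H\otimes K\otimes H$ with $\|U-1\|<\ep$ such that
$M_1=UM_0U^*$ is contained in $P$ and
$$M_1'\cap P\cong Q .$$
\end{thm}

\begin{proof}
We may assume $Q\subset B(K)$. Choose a unitary representation $\omega$ of $G$ on
$K$ with $\omega(G)''=Q'$. We arrange that each term of the sequence $(\omega(g_i))$
is repeated infinitely often, and that $1$ is one of the terms. Let
$\sigma=\omega\otimes\lambda$ and $N=B(K)\vt L(G)$. Take $r>0$ with
$16r<\min(\ep,1)$. Lemmas \ref{const}, \ref{close} and \ref{spatial} give a unitary
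$U$ with $\|U-1\|<\ep$ and $\Pi_r=U\Pi_0(\cdot)U^*$. Hence
$M_1=\Pi_r(G)''\subset P$.

Since $V\in P$ and $P'=1\otimes1\otimes\rho(G)''$, the algebra $M_1'\cap P$ is
isomorphic to $\cR'$, where $\cR$ is the weakly closed span of the unitaries
\begin{equation}\label{gens}
\pi_r(g)\otimes\omega(g)\otimes\lambda(g)\rho(g')\qquad(g,g'\in G).
\end{equation}
As $i\to\infty$ we have $\pi_r(g_i)\to rp$ and $\lambda(g_i)\rho(g_i)\to p$ weakly, as
one sees on the basis. Let $i\to\infty$ along the indices for which
$\omega(g_i)=\omega(g_j)$. Since $r\ne0$, we find that
$p\otimes\omega(g_j)\otimes p\in\cR$ for every $j$. In particular the projection
$q=p\otimes1\otimes p$ is in $\cR$. On the other hand, the compression of
\eqref{gens} by $q$ is a scalar multiple of $p\otimes\omega(g)\otimes p$. So if we
identify the range of $q$ with $K$, we have $q\cR q=Q'$.

By \eqref{vac} and induction on the length, $\delta_e$ is cyclic for $\pi_r$. Since
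$g'$ is arbitrary in \eqref{gens}, the range of $q$ is cyclic for $\cR$. Therefore
restriction to that range is an isomorphism from $\cR'$ onto $(q\cR q)'=Q$.
\end{proof}

\begin{cor}
There are arbitrarily close factors $M_0,M_1$ on a separable Hilbert space, both
isomorphic to $L(\F_\infty)$, that are not conjugate by any unitary in $M_0\vee M_1$.
\end{cor}

\begin{proof}
Take $Q=\CC$. Then $d(M_0,M_1)\le2\ep$ and $M_0\vee M_1\subset P$. But $M_0'\cap P$
contains $1\otimes B(K)\otimes1$, while $M_1'\cap P$ is trivial.
\end{proof}

\begin{rem}
In this example $M_0$ and $M_1$ both commute with the II$_1$ factor $P'$. The algebra
$M_0\vee P'$ is a II$_1$ factor, whereas $M_1\vee P'$ consists of all bounded
operators. So there is no analogue of Kadison--Kastler stability for commuting pairs
of factors. Note also that, by varying $Q$, we find a continuum of conjugacy classes
of subfactors of $P$ in every neighbourhood of $M_0$.
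\end{rem}

\section{Close subalgebras and injectivity}\label{s2}

A general non-injective algebra is not assumed to contain a free group factor.
Lemma \ref{const}(ii) allows us to use the following substitute, which comes from
\cite{Ha}. Its derivation is recalled in the appendix.

\begin{pro}\label{piece}
Let $P$ be a non-injective von Neumann algebra and let $\theta>0$. There are a
nonzero projection $f\in P$, a finite von Neumann subalgebra $N\subset fPf$ with unit
$f$, a conditional expectation $\mathcal E:fPf\to N$, and unitaries
$u_1,\dots,u_n\in N$ such that
$$\Big\|\sum\nolimits_{i=1}^nu_i\otimes\overline{u_i}\Big\|\le\theta n .$$
\end{pro}

Let $P$ be non-injective, and fix $t>0$ and $0<\ep<1$. Choose $\theta$ with
$8t\sqrt{2\theta}<\ep$ and apply Proposition \ref{piece}. Fix a tracial state $\tau$
on $N$. Let $G=\F_n$, $\sigma(g_i)=u_i$ and
$$r=t/\sqrt n .$$
By Lemma \ref{const}, $\sigma$ has constant $\kappa=\sqrt{2\theta n}$, and
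$r\le\kappa r=t\sqrt{2\theta}<\ep/8$. By Lemma \ref{close} we can define
$*$-homomorphisms $\iota,\Pi:C^*_\lambda(G)\to B(H)\vt P$ by
$$\iota(x)=x\otimes1,\qquad \Pi(x)=\Pi_r(x)+x\otimes(1-f),$$
and they satisfy
\begin{equation}\label{small}
\|\Pi-\iota\|_{cb}<\ep .
\end{equation}
The point is that this distance is small although $r\sqrt n$ may be large.

\begin{lem}\label{noext}
If $t>2$, the range of $\Pi$ is not contained in any injective von Neumann subalgebra
of $B(H)\vt P$.
\end{lem}

\begin{proof}
If it were, $\Pi$ would extend to a u.c.p.\ map $\widetilde\Pi:B(H)\to B(H)\vt P$.
Define a u.c.p.\ map $\Psi:B(H)\to N$ by
$\Psi(x)=\mathcal E(f\,\widetilde\Pi(x)_{e,e}\,f)$. By \eqref{entry},
$\Psi(\lambda(g_i))=ru_i$. Since $\lambda(g_i)=L_{g_i}+L_{g_i^{-1}}^*$, we get
$$ru_i=a_i+b_i^*\qquad\text{with}\qquad a_i=\Psi(L_{g_i}),\quad b_i=\Psi(L_{g_i^{-1}}).$$
By \eqref{ranges} and the Schwarz inequality for $\Psi$, both $\sum a_ia_i^*$ and
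$\sum b_ib_i^*$ have norm at most $1$. As $\tau$ is a trace, the seminorm
$\|x\|_2=\tau(xx^*)^{1/2}$ is invariant under taking adjoints. Hence
$$t=r\sqrt n=\Big(\sum\|a_i+b_i^*\|_2^2\Big)^{1/2}
\le\Big(\sum\|a_i\|_2^2\Big)^{1/2}+\Big(\sum\|b_i\|_2^2\Big)^{1/2}\le2,$$
a contradiction.
\end{proof}

The positive direction uses only familiar averaging arguments, as in \cite{C1,C2}.

\begin{lem}\label{pos}
Assume that $P\subset B(\cH)$ has {\rm(FI)}. Let $\alpha_0,\alpha_1:A\to P$ be
$*$-homomorphisms with $\|\alpha_1-\alpha_0\|_{cb}\le\ep<1$. Then there is a unitary
$W\in P$ such that $\alpha_1=W\alpha_0(\cdot)W^*$ and $\|W-1\|\le2\ep$.
\end{lem}

\begin{proof}
By polar decomposition and \eqref{polar}, it suffices to find an intertwiner $X\in P$
with $\|X-1\|\le\ep$. We may work separately in each summand of a central
decomposition. So we may assume either that $P$ is injective or that it has a
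faithful normal tracial state.

In the first case, apply a conditional expectation from $B(\cH)$ onto $P$ to the
unitary given by Lemma \ref{spatial}.

In the second case, let $\mathcal C$ be the weak* closed convex hull of the elements
$\alpha_1(u)\alpha_0(u)^*$, where $u$ runs over the unitaries of $A$. All its points
are within $\ep$ of $1$. It has a unique element $X$ of smallest $L_2$-norm. The maps
$Y\mapsto\alpha_1(u)Y\alpha_0(u)^*$ preserve $\mathcal C$ and the $L_2$-norm, so they
fix $X$. Since the unitaries span $A$, $X$ is an intertwiner.
\end{proof}

\begin{thm}\label{ambient}
Let $P\subset B(\cH)$ be a von Neumann algebra.
\begin{itemize}
\item[\rm(i)] Assume that $P$ has {\rm(FI)}. Let $M_0\subset P$ be a von Neumann
subalgebra, and let $U\in B(\cH)$ be a unitary with $\|U-1\|<1/2$ and
$UM_0U^*\subset P$. Then there is a unitary $W\in P$ such that $WxW^*=UxU^*$ for all
$x\in M_0$ and $\|W-1\|\le4\|U-1\|$.
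\item[\rm(ii)] Assume that $P$ fails {\rm(FI)}. For every $\ep>0$ there are von
Neumann subalgebras $M_0,M_1\subset P$ and a unitary $U\in B(\cH)$ with $\|U-1\|<\ep$
and $M_1=UM_0U^*$, such that no $*$-automorphism of $P$ maps $M_0$ onto $M_1$.
\end{itemize}
\end{thm}

\begin{proof}
(i) Apply Lemma \ref{pos} to the inclusion of $M_0$ and to $x\mapsto UxU^*$. Their
c.b.\ distance is at most $2\|U-1\|$.

(ii) We may assume $\ep<1$. Suppose first that $P$ is properly infinite, and hence
non-injective. Construct $\iota$ and $\Pi$ with $t=3$. Since $H$ is separable,
$B(H)\vt P$ is isomorphic to $P$, and we use this to regard $\iota$ and $\Pi$ as maps
into $P$. Let $M_0$ and $M_1$ be the von Neumann algebras generated by their
respective ranges. By \eqref{small} and Lemma \ref{spatial}, $M_1=UM_0U^*$ with
$\|U-1\|<\ep$. Now $M_0$ lies in an injective subalgebra of $P$, namely the copy of
$B(H)\otimes1$. By Lemma \ref{noext}, $M_1$ does not. So no automorphism of $P$ maps
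$M_0$ onto $M_1$.

In general, let $z$ be the central projection for which $zP$ is the properly infinite
summand. Apply the preceding case to $zP$, add $\CC(1-z)$ to both subalgebras, and add
$1-z$ to $U$. The first subalgebra still lies in an injective one. If the second were
contained in an injective $Q\subset P$, then $z\in Q$, and $zQ$ would be an injective
subalgebra of $zP$ containing the range of $\Pi$, which is impossible.
\end{proof}

Our main result follows by passing to commutants.

\begin{thm}\label{main}
Let $M\subset B(\cH)$ be a von Neumann algebra.
\begin{itemize}
\item[\rm(i)] Assume that $M'$ has {\rm(FI)}. For every unitary $U$ with
$\|U-1\|<1/2$ there is a unitary $W\in M\vee UMU^*$ such that $WxW^*=UxU^*$ for all
$x\in M$ and $\|W-1\|\le5\|U-1\|$.
\item[\rm(ii)] Assume that $M'$ fails {\rm(FI)}. For every $\ep>0$ there is a unitary
$U$ with $\|U-1\|<\ep$ such that no unitary $W\in M\vee UMU^*$ satisfies
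$WMW^*=UMU^*$.
\end{itemize}
\end{thm}

\begin{proof}
(i) Let $Q=(M\vee UMU^*)'$. Both $Q$ and $U^*QU$ lie in $M'$. By Theorem
\ref{ambient}(i) there is a unitary $Y\in M'$ with $\|Y-1\|\le4\|U-1\|$ and
$YxY^*=U^*xU$ for $x\in Q$. Then $W=UY$ commutes with $Q$, so $W\in M\vee UMU^*$.
Since $Y\in M'$, $W$ has the required properties.

(ii) Apply Theorem \ref{ambient}(ii) to $P=M'$, and call the resulting unitary $U^*$.
Thus $M_0$ and $M_1=U^*M_0U$ lie in $M'$, so $M_0$ commutes with both $M$ and
$UMU^*$. Suppose that a unitary $W\in M\vee UMU^*$ satisfies $WMW^*=UMU^*$. Then
$U^*W$ normalizes $M$, and so it induces an automorphism of $M'$. Since $W$ commutes
with $M_0$, this automorphism maps $M_0$ onto $U^*M_0U=M_1$, a contradiction.
\end{proof}

Recall that $M$ is injective if and only if $M'$ is. So case (ii) applies to every
non-injective algebra of type III, on any Hilbert space. It also applies to every
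non-injective algebra acting with infinite multiplicity. Case (i) applies to every
II$_1$ factor in standard form.

\begin{cor}
{\rm(i)} A von Neumann algebra $M$ is injective if and only if, in each faithful
normal representation of $M$, every von Neumann algebra $M_1$ sufficiently close to
$M$ is conjugate to $M$ by a unitary in $M\vee M_1$.

{\rm(ii)} A unital $C^*$-algebra $A$ is nuclear if and only if there is $\ep>0$ such
that any two representations $\alpha_0,\alpha_1$ of $A$ on a common Hilbert space with
$\|\alpha_1-\alpha_0\|_{cb}<\ep$ are equivalent by a unitary in
$(\alpha_0(A)\cup\alpha_1(A))''$.
\end{cor}

\begin{proof}
(i) The ``only if'' part is Christensen's theorem \cite[\S4]{C3}, quoted at the
beginning of this note. For the converse, apply Theorem \ref{main}(ii) to a
representation with infinite multiplicity.

(ii) By \cite{CE}, $A$ is nuclear if and only if $A^{**}$ is injective. In that case
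$\alpha_0(A)'$ is injective, and Lemma \ref{spatial} and Theorem \ref{main}(i) show
that $\ep=1/2$ works. Otherwise, let $\alpha_0$ be an infinite multiple of the
universal representation. Take $\alpha_1=U\alpha_0(\cdot)U^*$, with $U$ given by
Theorem \ref{main}(ii) for $M=\alpha_0(A)''$.
\end{proof}

\begin{rem}
None of the proofs in this note uses \cite{OA}. That preprint states that for each
$\ep>0$ there is a universal $\delta>0$ such that $d(M,M_1)<\delta$ implies
$M_1=UMU^*$ with $\|U-1\|<\ep$. Granting this, parts (i) of Theorems \ref{ambient}
and \ref{main} apply to all sufficiently close pairs of algebras.
\end{rem}

\section{The Bures distance}

We close with another consequence of the estimate \eqref{small}. Let
$\Phi_0,\Phi_1:A\to P$ be u.c.p.\ maps. Kretschmann, Schlingemann and Werner
\cite{KSW} define their Bures distance by
$$\beta(\Phi_0,\Phi_1)=\inf\|2-\Phi_{01}(1)-\Phi_{10}(1)\|^{1/2},$$
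where the infimum is over all c.p.\ maps $[\Phi_{jk}]_{j,k=0,1}:A\to M_2(P)$ with
$\Phi_{jj}=\Phi_j$. It measures how close Stinespring dilations of the two maps can
be chosen over $P$, and it never exceeds $\sqrt2$. They prove that
\begin{equation}\label{ksw}
\beta(\Phi_0,\Phi_1)\le\|\Phi_1-\Phi_0\|_{cb}^{1/2}
\end{equation}
when $P$ is injective, and they obtain only a lower bound for $\beta$ in general. See
\cite{BS} for a treatment by Hilbert modules and for counterexamples with particular
range algebras. We show that no version of \eqref{ksw} holds for any non-injective
von Neumann algebra, even a finite one.

\begin{thm}
Let $P$ be a non-injective von Neumann algebra and let $0<\ep<1$. There are
$n<\infty$ and u.c.p.\ maps $\Phi_0,\Phi_1:C^*_\lambda(\F_n)\to P$ such that
$$\|\Phi_1-\Phi_0\|_{cb}<\ep\qquad\text{and}\qquad\beta(\Phi_0,\Phi_1)^2\ge2-\ep .$$
\end{thm}

\begin{proof}
Use the construction of \S\ref{s2} with $t=4/\ep$. Let $A=C^*_\lambda(\F_n)$,
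$\Phi_0(x)=\iota(x)_{e,e}$ and $\Phi_1(x)=\Pi(x)_{e,e}$. The first inequality follows
from \eqref{small}.

Let $[\Phi_{jk}]$ be as in the definition of $\beta$, and put
$\Psi_{jk}(x)=\mathcal E(f\Phi_{jk}(x)f)$. Then $[\Psi_{jk}]:A\to M_2(N)$ is c.p. We
have $\Psi_{11}(\lambda(g))=r^{|g|}\sigma(g)$, and $\Psi_{00}(\lambda(g))=0$ for
$g\ne e$. Take the direct sum of two copies of the algebraic tensor product
$A\otimes N$, labelled $0$ and $1$. By complete positivity, the formula
$$\big\langle(x\otimes y)_k,(x'\otimes y')_j\big\rangle
=\tau\big(y'^*\,\Psi_{jk}(x'^*x)\,y\big)$$
defines a positive semidefinite form on it. Consider the unit vectors
$\xi_j=(1\otimes f)_j$ and the vectors
$$\eta_1=\frac1n\sum_i\big(\lambda(g_i)\otimes u_i^*\big)_1,\qquad
\eta_0=\frac1n\sum_i\big(\lambda(g_i)^*\otimes u_i\big)_0 .$$
From the values of $\Psi_{00}$ and $\Psi_{11}$ we get
$$\|\eta_0\|^2=\frac1n,\qquad\langle\eta_1,\xi_1\rangle=r,\qquad
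\|\eta_1\|^2=r^2+\frac{1-r^2}{n}.$$
So $\|\eta_1-r\xi_1\|^2\le1/n$. Since $\tau$ is a trace,
$$\langle\eta_1,\xi_0\rangle
=\frac1n\sum_i\tau\big(\Psi_{01}(\lambda(g_i))\,u_i^*\big)
=\langle\xi_1,\eta_0\rangle .$$
It follows that
$$r\,|\langle\xi_1,\xi_0\rangle|\le\|r\xi_1-\eta_1\|+\|\eta_0\|\le2/\sqrt n,$$
that is, $|\tau(\Psi_{01}(1))|\le2/t$. Applying the state
$y\mapsto\tau(\mathcal E(fyf))$ of $P$, we conclude that
$$\|2-\Phi_{01}(1)-\Phi_{10}(1)\|\ge2-4/t=2-\ep .$$
\end{proof}

\section*{Appendix}

We prove Proposition \ref{piece}, following the reduction to the finite case in
\cite[\S2]{Ha}. We first find $f$, $N$ and $\mathcal E$ as in the statement, with $N$
finite and non-injective.

If the finite summand of $P$ is non-injective, we take $N$ to be that summand.
Otherwise the properly infinite summand is non-injective, and we may assume that $P$
is properly infinite. Let
$$\widetilde P\subset P\vt B(L_2(\RR))\cong P$$
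be the crossed product of $P$ by the modular group of a faithful normal semifinite
weight. We use three facts from Takesaki's duality theory \cite[Ch.~X and XII]{Ta}.
The algebra $\widetilde P$ is semifinite. It is the fixed point algebra of an action
of $\RR$ on $P\vt B(L_2(\RR))$. The fixed point algebra of the dual action of $\RR$ on
$\widetilde P$ is isomorphic to $P$.

Averaging against an invariant mean on $\RR$ gives conditional expectations onto both
fixed point algebras. The second one shows that $\widetilde P$ is not injective. Let
$(f_\alpha)$ be a net of finite projections of $\widetilde P$ increasing to $1$.
Suppose that every $f_\alpha\widetilde Pf_\alpha$ were injective. Choose conditional
expectations $\mathcal E_\alpha$ onto these corners from the algebras of all operators
on the ranges of the $f_\alpha$. A pointwise weak* cluster point of the maps
$x\mapsto\mathcal E_\alpha(f_\alpha xf_\alpha)$ would be a contractive projection onto
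$\widetilde P$, which is impossible. So $N=f\widetilde Pf$ is non-injective for some
finite projection $f$. The first expectation restricts to the required
$\mathcal E:fPf\to N$.

Haagerup's criterion \cite[Lemma 2.2]{Ha} states that a von Neumann algebra $N$ is
finite and injective if and only if
$$\Big\|\sum\nolimits_{j=1}^mzv_j\otimes\overline{zv_j}\Big\|=m$$
for every nonzero central projection $z$ and every finite family of unitaries
$v_1,\dots,v_m$ in $N$. In our case there are therefore $z$ and $v_1,\dots,v_m$ for
which this norm equals $\theta_0m$ with $\theta_0<1$. Replace $f$ by $z$, $N$ by $zN$,
and $\mathcal E$ by its restriction to $zPz$. Let $(u_i)$ be the family of all
$n=m^k$ products of $k$ of the unitaries $zv_j$. Then
$$\Big\|\sum u_i\otimes\overline{u_i}\Big\|
=\Big\|\Big(\sum zv_j\otimes\overline{zv_j}\Big)^k\Big\|\le\theta_0^k\,n,$$
and it suffices to choose $k$ with $\theta_0^k\le\theta$. \qed

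\end{document}
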